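\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand\cl{\operatorname{cl}}
\newcommand\cee{\mathfrak{c}}
\newcommand\OGA{\mathsf{OGA}}
\newcommand\PFA{\mathsf{PFA}}
\newcommand\MA{\mathsf{MA}}
\newcommand\CH{\mathsf{CH}}
\newcommand\ZFC{\mathsf{ZFC}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\calF{\mathcal{F}}
\newcommand\calO{\mathcal{O}}
\newcommand\calR{\mathcal{R}}
\newcommand\calU{\mathcal{U}}
\newcommand\calW{\mathcal{W}}
\newcommand\pow{\mathcal{P}}
\newcommand\restr{\mathbin{\upharpoonright}}
\newcommand\seq[1]{\langle{#1}_\alpha:\alpha\in\omega_1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{$\OGA$, $\omega_1$-free compact spaces and small diagonals}
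\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Open Graph Axiom implies that in a compact Hausdorff space of countable
tightness every point of uncountable character is the limit of a non-trivial
$\omega_1$-sequence.
It therefore implies that compact spaces without converging
$\omega_1$-sequences are first-countable, and that compact spaces with a small
diagonal are metrizable.
We also show that the last statement is not provable in $\ZFC$, which solves
a problem of Hu\v{s}ek.
\end{abstract}

\maketitle

\section*{Introduction}

Juh\'asz asked whether a compact Hausdorff space must either be
first-countable or contain a non-trivial converging $\omega_1$-sequence.
This dichotomy holds under $\CH$~\cite{JSz} and in many ccc extensions of
models of~$\CH$~\cite{DH14}, and it fails in a model of Juh\'asz, Koszmider
and Soukup~\cite{JKS}.
Dow and Hart~\cite{DH} derived it from the Proper Forcing Axiom, and showed,
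using a space from~\cite{Dow}, that it does not follow from
$\MA+{\cee=\aleph_2}$.

Our main result, in Section~\ref{sec:main}, improves the theorem of Dow and
Hart in two ways.
First, $\PFA$ is replaced by one of its consequences, Todor\v{c}evi\'c's Open
Graph Axiom, which needs no large cardinals.
Second, the limit can be prescribed: if the space has countable tightness then
\emph{every} point of uncountable character is the limit of an
$\omega_1$-sequence.
The argument in~\cite{DH} does not give this even under~$\PFA$, since it
relies on the absence of converging $\omega_1$-sequences throughout the space.

One would like to know how much of this survives without extra axioms.
The best known consequence of the dichotomy is that compact spaces with a
small diagonal are metrizable.
This was proved from $\CH$ by Juh\'asz and Szentmikl\'ossy~\cite{JSz} and
from $\PFA$ by Dow and Pavlov~\cite{DP}; whether it holds in $\ZFC$ is a
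problem that goes back to Hu\v{s}ek~\cite{Hu}.
In Section~\ref{sec:example} we solve it in the negative: consistently there
is a counterexample to the dichotomy that has a small diagonal.
It can coexist with $\MA$ and any regular value of~$\cee$ from~$\aleph_2$ on,
and it exists outright under $\MA_{\aleph_2}+\square_{\omega_1}$.

Section~\ref{sec:consequences} contains applications of both results.

\section{Some preliminaries}

All spaces are Tychonoff.

\subsection*{Converging sequences and small diagonals}

A sequence $\seq{x}$ \emph{converges} to a point if each neighbourhood of that
point contains $x_\alpha$ for all but countably many~$\alpha$.
Converging sequences are understood to be injective, and a space is
\emph{$\omega_1$-free} if it has no converging $\omega_1$-sequences.

A space $X$ has a \emph{small diagonal} if every uncountable subset of~$X^2$
that misses the diagonal has an uncountable subset whose closure misses the
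diagonal.
Such a space is $\omega_1$-free: if $\seq{x}$ converges to~$x$, consider the
pairs $\langle x,x_\alpha\rangle$.

\subsection*{Tightness and $\pi$-nets}

A compact $\omega_1$-free space has countable tightness~\cite{JSz}.
We need three more facts about a compact space~$X$, for which see~\cite{Ju}.
It has countable tightness if and only if it contains no free
$\omega_1$-sequence (Arhangel'ski\u\i).
If it has countable tightness then so does~$X^2$ (Malykhin), and every point
of~$X$ has a countable local $\pi$-base (\v{S}apirovski\u\i).

A \emph{$\pi$-net} at a point~$x$ is a family of non-empty sets such that each
neighbourhood of~$x$ contains one of them.
The conclusion of the next lemma was obtained in~\cite{DH14} for some cluster
point of~$\calF$; we need it for all of them.

\begin{lemma}\label{lem:net}
Let $X$ be compact and of countable tightness, let $\calF$ be a countable
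filter base on a subset~$D$ of~$X$, and let $x\in\bigcap_{F\in\calF}\cl F$.
Then $x$ has a countable $\pi$-net of subsets of~$D$, each of which meets
every member of~$\calF$.
\end{lemma}

\begin{proof}
Put $H=\bigcap_{F\in\calF}\cl F$.
Take open sets~$V_n$ whose traces on~$H$ form a local $\pi$-base at~$x$
in~$H$, and open sets $W_n$ that meet~$H$ and satisfy $\cl W_n\subseteq V_n$.
Each set $W_n\cap F$, with $F\in\calF$, meets all members of~$\calF$.
If $O$ is an open neighbourhood of~$x$ then $\cl W_n\cap H\subseteq O$ for
some~$n$, and by compactness $\cl W_n\cap\cl F\subseteq O$ for
some $F\in\calF$.
\end{proof}

\subsection*{The Open Graph Axiom}

A graph on a space~$T$ is \emph{open} if its edge relation is open in~$T^2$.
The axiom $\OGA$, also called the Open Colouring Axiom, says that if $T$ is
separable and metrizable then every open graph on~$T$ either has an
uncountable clique or is covered by countably many sets that contain no edges.
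It follows from~$\PFA$, and $\OGA+\MA+{\cee=\aleph_2}$ is consistent relative
to~$\ZFC$; see~\cite{To89,Ve}.

\subsection*{$\Delta$-functions}

Let $f$ assign to each $\{\alpha,\beta\}\in[\omega_2]^2$ a countable subset
of $\min\{\alpha,\beta\}$.
Following Baumgartner and Shelah~\cite{BS} we call $f$ a
\emph{$\Delta$-function} if every uncountable family of finite subsets
of~$\omega_2$ has distinct members $s$ and~$s'$ such that, whenever
$\tau\in s\cap s'$, $\alpha\in s\setminus s'$ and $\beta\in s'\setminus s$,
\begin{itemize}
\item[($\Delta1$)] if $\tau<\alpha,\beta$ then $\tau\in f\{\alpha,\beta\}$;
\item[($\Delta2$)] if $\tau<\beta$ then
   $f\{\alpha,\tau\}\subseteq f\{\alpha,\beta\}$, and if $\tau<\alpha$ then
   $f\{\beta,\tau\}\subseteq f\{\alpha,\beta\}$.
\end{itemize}
Such a function exists under $\square_{\omega_1}$, and hence in~$L$;
see \cite[Section~7.4]{To07}.

\section{A small diagonal is not enough}\label{sec:example}

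\begin{theorem}\label{thm:example}
Assume there is a $\Delta$-function.
Then there is a compact space that has a small diagonal and is not
first-countable
\begin{enumerate}
\item in the extension by a certain ccc partial order of
      cardinality~$\aleph_2$, and in every further extension that preserves
      $\aleph_1$ and~$\aleph_2$;
\item in the ground model, if $\MA_{\aleph_2}$ holds there.
\end{enumerate}
One can take the space to be a convex subset of $\R^{\omega_2}$ or,
alternatively, to be zero-dimensional.
\end{theorem}

The partial order is a linear analogue of those used to add scattered spaces
in~\cite{BS}, by Rabus~\cite{Ra}, and by Juh\'asz and Soukup~\cite{JS}, and
our amalgamation is modelled on the one in~\cite{JS}.
The description of preduals of~$\ell_1$ by triangular matrices goes back
to~\cite{LL}; for forcing such spaces with finite-dimensional approximations
see~\cite{LT}.
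What linearity gives us is the freedom to insert a very small new column
anywhere in a finite matrix.

\subsection*{Matrices}

Let $\FF$ be $\R$ for the convex example, and the field of $2$-adic numbers
for the zero-dimensional one; $|\cdot|$ is the absolute value of~$\FF$.
Fix $w\in\Q$ with $|w|=\frac12$, and put $w_{\lambda+n}=w^n$ whenever
$n\in\omega$ and $\lambda$ is zero or a limit.

A \emph{matrix} on a set $S\subseteq\omega_2$ is a function $m:S^2\to\Q$ such
that
\[
m(\xi,\beta)=0\text{ if }\xi>\beta,\qquad m(\beta,\beta)=1,\qquad
|m(\xi,\beta)|\le|w_\beta|\text{ if }\xi<\beta.
\]
Let $\ell_1(S)$ be the space of all $v:S\to\FF$ with
$\|v\|=\sum_\xi|v(\xi)|<\infty$.
Its unit vectors are denoted~$\delta_\xi$, and for $R\subseteq S$ we
regard $\ell_1(R)$ as a subspace of~$\ell_1(S)$.
For $v\in\ell_1(S)$ and $\beta\in S$ put
\[
\hat v(\beta)=\sum_\xi v(\xi)\,m(\xi,\beta).
\]
Then $|\hat v(\beta)|\le\|v\|$, and $\hat v(\beta)$ depends only on
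$v\restr(\beta+1)$.

If $R\subseteq S$ is finite then $m\restr R^2$ is invertible, so there is
exactly one $u\in\ell_1(R)$ with $\hat u\restr R=\hat v\restr R$.
We call it~$P_Rv$.
Thus $P_R$ is a bounded linear projection onto~$\ell_1(R)$, of norm
$\sup_\xi\|P_R\delta_\xi\|$, and $P_Rv=0$ if and only if $\hat v$ vanishes
on~$R$.
Uniqueness gives
\begin{equation}\label{eq:proj}
P_RP_T=P_R\text{ if }R\subseteq T,\qquad\text{and}\qquad
P_{R\cap\gamma}v=(P_Rv)\restr\gamma\text{ for all ordinals }\gamma.
\end{equation}
The vector $P_Rv$ does not change when $m$ is extended to a larger set.

\begin{definition}
A matrix $m$ on $\omega_2$ is \emph{good} if
\begin{itemize}
\item[(G1)] every finite subset of~$\omega_2$ is contained in a finite set~$s$
      with $\|P_s\|\le1$;
\item[(G2)] whenever $\lambda<\omega_2$ is a limit, $F\subseteq\lambda$ is
      finite and $\xi\in F$, there is $\beta\in[\lambda,\lambda+\omega)$ such
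      that $m(\xi,\beta)=w_\beta$ and $m(\eta,\beta)=0$ for
      $\eta\in F\setminus\{\xi\}$.
\end{itemize}
\end{definition}

Given a good matrix, our space is
\[
K=\{\hat v: v\in\ell_1(\omega_2),\ \|v\|\le1\}\subseteq\FF^{\omega_2},
\]
with the product topology.
It is convex in the real case and zero-dimensional in the $2$-adic case.

\begin{lemma}\label{lem:compact}
The space $K$ is compact.
\end{lemma}

\begin{proof}
As $K$ lies in a power of the compact set $\{t\in\FF:|t|\le1\}$ we need only
show that it is closed.
Let $y\in\cl K$.
If $\|P_s\|\le1$ then the projection of~$K$ to~$\FF^s$ is the compact set
$\{\hat u\restr s:u\in\ell_1(s),\ \|u\|\le1\}$.
So for each such~$s$ there is $u_s\in\ell_1(s)$ with $\|u_s\|\le1$ and
$\hat u_s\restr s=y\restr s$.

We define $v$ recursively by
\[
v(\beta)=y(\beta)-\sum_{\xi<\beta}v(\xi)\,m(\xi,\beta),
\]
and verify at the same time that $\|v\restr\gamma\|\le1$ for all
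$\gamma\le\omega_2$.
This makes the sums meaningful and shows that $y=\hat v\in K$.

Limit stages are clear.
Let $\gamma=\beta+1$ and $a=v\restr\gamma$.
By the inductive assumption $a\in\ell_1(\gamma)$, and $\hat a$ agrees
with~$y$ on~$\gamma$.
Given $\varepsilon>0$, use (G1) to find~$s$ with $\|P_s\|\le1$ and
$\sum_{\xi\notin s}|a(\xi)|<\varepsilon$.
Then $\|a-P_sa\|\le2\varepsilon$.
By~\eqref{eq:proj},
\[
(P_sa)\restr\gamma=P_{s\cap\gamma}a=P_{s\cap\gamma}u_s=u_s\restr\gamma .
\]
Since $a=a\restr\gamma$ it follows that $\|a\|\le1+2\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
If $\lambda<\omega_2$ is a limit and $v\in\ell_1(\lambda)$ is non-zero then
$\hat v(\lambda+n)\neq0$ for some~$n\in\omega$.
The space $K$ has a small diagonal and is not first-countable.
\end{lemma}

\begin{proof}
Take $\xi$ with $v(\xi)\neq0$ and a finite $F\subseteq\lambda$ that
contains~$\xi$ and satisfies $\sum_{\eta\notin F}|v(\eta)|<|v(\xi)|$.
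For $\beta$ as in~(G2) we have
\[
|\hat v(\beta)|\ge|w_\beta|\Bigl(|v(\xi)|-\sum_{\eta\notin F}|v(\eta)|\Bigr)>0 .
\]

Now let $\langle\hat u_\alpha,\hat v_\alpha\rangle$, for $\alpha\in\omega_1$,
be distinct points of~$K^2$ off the diagonal.
Members of $\ell_1(\omega_2)$ have countable supports, so all differences
$u_\alpha-v_\alpha$ lie in~$\ell_1(\lambda)$ for a single limit
$\lambda<\omega_2$.
Hence there are $n$ and $\varepsilon>0$ such that uncountably many of our
points belong to
$\{\langle x,y\rangle:|x(\lambda+n)-y(\lambda+n)|\ge\varepsilon\}$.
This is a closed set that misses the diagonal.

Finally, $\hat\delta_\xi$ is a non-zero point of~$K$ that vanishes
below~$\xi$.
So every $G_\delta$-set that contains~$0$ contains $\hat\delta_\xi$ for all
large enough~$\xi$.
\end{proof}

\subsection*{Adding a good matrix}

Fix a $\Delta$-function~$f$.
Call a subset $R$ of a finite set~$s$ \emph{closed in~$s$} if
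$f\{\alpha,\beta\}\cap s\subseteq R$ for all distinct $\alpha,\beta\in R$.
If $s\subseteq t$ and $R$ is closed in~$t$ then $R\cap s$ is closed in~$s$.

A condition in $\PP$ is a pair $\langle s,m\rangle$, where $m$ is a matrix on
the finite set $s\subseteq\omega_2$ such that
\begin{equation}\label{eq:cond}
\|P_R\delta_\xi\|<1\quad\text{whenever $R$ is closed in $s$ and
$\xi\in s\setminus R$.}
\end{equation}
In particular $\|P_R\|\le1$ on $\ell_1(s)$ for closed~$R$.
We put $\langle t,m'\rangle\le\langle s,m\rangle$ if $m'$ extends~$m$ and
$\|P_s\|\le1$ on~$\ell_1(t)$.
This relation is transitive by~\eqref{eq:proj}.

\begin{lemma}\label{lem:dense}
There are $\aleph_2$ many dense subsets of~$\PP$ such that the union of the
matrices in any filter that meets them all is a good matrix.
\end{lemma}

\begin{proof}
Let $\langle s,m\rangle\in\PP$, and let $\varepsilon>0$ be such that all norms
in~\eqref{eq:cond} are less than $1-\varepsilon$.
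Suppose $\beta\notin s$ and extend~$m$ to a matrix on $s\cup\{\beta\}$ such
that $m(\beta,\xi)=0$ and $|m(\xi,\beta)|\le\varepsilon/2$ for all $\xi\in s$.
We claim that the result is a condition below~$\langle s,m\rangle$.

As $\hat\delta_\beta$ is the characteristic function of~$\{\beta\}$ we have
$P_R\delta_\beta=0$ for all $R\subseteq s$.
If $R$ is closed in $s\cup\{\beta\}$ and $\xi\in s\setminus R$ then
$P_R\delta_\xi=u+c\,\delta_\beta$, where $u=P_{R\cap s}\delta_\xi$, and where
$c=0$ if $\beta\notin R$ and $c=m(\xi,\beta)-\hat u(\beta)$ if $\beta\in R$.
Since $\|u\|<1-\varepsilon$ and $|c|\le\varepsilon$, the claim follows.

Taking all new off-diagonal entries to be zero we see that, for each~$\beta$,
the conditions with $\beta\in s$ form a dense set.
Next let $\lambda$, $F$ and $\xi$ be as in~(G2), and assume $F\subseteq s$.
Choose $\beta\in[\lambda,\lambda+\omega)\setminus s$ with
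$|w_\beta|\le\varepsilon/2$, put $m(\xi,\beta)=w_\beta$, and let the other new
off-diagonal entries be zero.
This shows that the conditions that witness this instance of~(G2) form a dense
set.

A filter that meets all these sets yields a matrix on~$\omega_2$ that
satisfies~(G2).
If $\langle s,m\rangle$ is in the filter and $\xi\in\omega_2$ then some
stronger condition in the filter mentions~$\xi$, and so
$\|P_s\delta_\xi\|\le1$.
This gives~(G1).
\end{proof}

\begin{lemma}\label{lem:ccc}
The partial order $\PP$ is ccc.
\end{lemma}

\begin{proof}
Let an uncountable set of conditions be given.
A finite set carries only countably many matrices, so we may assume that the
domains are distinct and form a $\Delta$-system with root~$r$, and that the
matrices agree on~$r^2$.
As the values of~$f$ are countable we may also assume that $r$ is closed in
each domain.
Take two of the conditions, $p$ and~$p'$, whose domains $s$ and~$s'$ satisfy
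($\Delta1$) and~($\Delta2$).

Extend the two matrices to $t=s\cup s'$ as follows.
For $\xi\in s\setminus r$ and $\beta\in s'\setminus r$ compute
$u=P_r\delta_\xi$ in~$p$ and let $m(\xi,\beta)$ be $\hat u(\beta)$, as
computed in~$p'$.
Do the same with $p$ and $p'$ interchanged.
The result is a matrix: $\|u\|<1$ gives $|m(\xi,\beta)|\le|w_\beta|$, and
$u\restr\xi=P_{r\cap\xi}\delta_\xi=0$ gives $m(\xi,\beta)=0$ if $\beta<\xi$.

The definition ensures that
\begin{equation}\label{eq:amalgam}
P_{s'}v=P_rv\text{ for }v\in\ell_1(s),\qquad\text{and}\qquad
P_sv=P_rv\text{ for }v\in\ell_1(s').
\end{equation}
Hence $P_s$ and $P_{s'}$ have norm at most~$1$ on~$\ell_1(t)$, and
$\langle t,m\rangle$ extends $p$ and~$p'$, provided it
satisfies~\eqref{eq:cond}.
To check this we use the following fact and its mirror image.
\begin{itemize}
\item[$(*)$] If $v\in\ell_1(s)$, $\gamma\in s'\setminus r$ and $\hat v$
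vanishes on $r\cap\gamma$, then $\hat v$ vanishes on $s'\cap(\gamma+1)$.
\end{itemize}
Indeed, \eqref{eq:proj} and \eqref{eq:amalgam} give
$P_{s'\cap(\gamma+1)}v=(P_rv)\restr(\gamma+1)=P_{r\cap\gamma}v=0$.

Let $R$ be closed in~$t$ and let $\xi\in t\setminus R$.
Suppose first that $R\subseteq s'$.
If $\xi\in s'$ then \eqref{eq:cond} holds because $p'$ is a condition.
Otherwise
$\|P_R\delta_\xi\|=\|P_RP_{s'}\delta_\xi\|\le\|P_r\delta_\xi\|<1$.
The case $R\subseteq s$ is symmetric.

In the remaining case let $\alpha=\max(R\setminus s')$ and
$\beta=\max(R\setminus s)$.
By symmetry we may assume $\alpha<\beta$.
By~($\Delta1$) we have $r\cap\alpha\subseteq R$.

Let $\eta\in s'$ and $v=\delta_\eta-P_{R\cap s'}\delta_\eta$.
Then $\hat v$ vanishes on $R\cap s'$, which contains $r\cap\alpha$.
By the mirror image of~$(*)$ it vanishes on $s\cap(\alpha+1)$ too, and hence
on all of~$R$.
Therefore $P_R\delta_\eta=P_{R\cap s'}\delta_\eta$.
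This proves~\eqref{eq:cond} if $\xi\in s'$, and it also shows that
\begin{equation}\label{eq:half}
\|P_R\|\le1\quad\text{on }\ell_1(R\cup s').
\end{equation}

Finally let $\xi\in s\setminus r$, and put $T=(R\cap s)\cup(r\cap\beta)$.
We check that $T$ is closed in~$s$.
Since $R\cap s$ is closed in~$s$ we need only consider pairs
$\{\gamma,\tau\}\subseteq T$ with $\tau\in r\cap\beta$.
If $\gamma\in r$ then $f\{\gamma,\tau\}\cap s\subseteq r\cap\tau\subseteq T$.
Otherwise $\gamma\in R\setminus s'$, and ($\Delta2$) gives
$f\{\gamma,\tau\}\cap s\subseteq f\{\gamma,\beta\}\cap s\subseteq R\cap s$.

As $\xi\notin T$ it follows that $\|P_T\delta_\xi\|<1$.
If $v=\delta_\xi-P_T\delta_\xi$ then $\hat v$ vanishes on~$T$, hence
by~$(*)$ on $s'\cap(\beta+1)$, and so on all of~$R$.
Thus $P_R\delta_\xi=P_RP_T\delta_\xi$.
Since $T\subseteq R\cup s'$, we conclude from~\eqref{eq:half} that
$\|P_R\delta_\xi\|<1$.
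\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Lemmas~\ref{lem:dense} and~\ref{lem:ccc} we obtain a good matrix by forcing
with~$\PP$, or by applying $\MA_{\aleph_2}$ to it.
Goodness is expressed in terms of finite submatrices, so it persists in
extensions that preserve $\aleph_1$ and~$\aleph_2$.
In each of these models Lemmas~\ref{lem:compact} and~\ref{lem:diagonal} apply
to the space~$K$ as computed there.
\end{proof}

\section{The main result}\label{sec:main}

\begin{theorem}[$\OGA$]\label{thm:main}
In a compact space of countable tightness every point of uncountable character
is the limit of a converging $\omega_1$-sequence.
Consequently, every compact $\omega_1$-free space is first-countable.
\end{theorem}

For the rest of this section $X$ is a compact space of countable tightness and
$z\in X$.
In the next three lemmas $D$ is a countable subset of~$X$ with $z\in\cl D$.
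A \emph{model} is a countable elementary substructure of some fixed, large
enough,~$H(\theta)$ that contains $X$, its topology, $z$ and~$D$.

As in~\cite{DH14,DH}, convergence will be witnessed by a Luzin-type family of
pairs of subsets of~$D$.
In~\cite{DH} those subsets are converging sequences, which are available
because $\PFA$ makes $X$ sequential.
We have only $\pi$-nets, so each point is represented by infinitely many pairs
and we must control any finite number of these at once.

\begin{definition}
A \emph{code} for a point~$y$ is a sequence
$\bigl\langle\langle a_n,b_n\rangle:n\in\omega\bigr\rangle$ of pairs of subsets
of~$D$ such that for all neighbourhoods $U$ of~$z$ and $V$ of~$y$ there is
an~$n$ with $a_n\subseteq U$ and $b_n\subseteq V$.
The code is \emph{tangled} over a model~$M$ if, for all $k\ge1$, every
subset of~$D^k$ that belongs to~$M$ and contains $\prod_{n<k}b_n$ meets
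$\prod_{n<k}a_n$.
\end{definition}

The following lemma contains our only use of~$\OGA$.
The extra factor $2^\omega$ in its proof is a device of Moore~\cite{Mo}.

\begin{lemma}[$\OGA$]\label{lem:oga}
Let $A\subseteq X\setminus\{z\}$.
Assume that every element of $H(\theta)$ belongs to a model over which some
point of~$A$ has a tangled code.
Then some $\omega_1$-sequence in~$A$ converges to~$z$.
\end{lemma}

\begin{proof}
Let $C$ be the set of codes for points of~$A$, viewed as a subspace of the
compact metrizable space $(\pow(D)^2)^\omega$.
For $p,q\in C$ write $p\to_kq$ if $a^p_n\cap b^q_n\neq\emptyset$ for all
$n\le k$; this is an open relation.
Join two points $\langle p,t\rangle$ and $\langle q,u\rangle$ of
$C\times2^\omega$ if $t\neq u$ and, with $k$ the first place where $t$ and~$u$
differ, $p\to_kq$ or $q\to_kp$.
This defines an open graph.

Suppose $C\times2^\omega=\bigcup_{j\in\omega}S_j$.
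We show that some~$S_j$ contains an edge.
For $\sigma\in2^{<\omega}$ let $C_{j,\sigma}$ be the set of those $p$ for which
there are $t\supseteq\sigma^\frown0$ and $u\supseteq\sigma^\frown1$ with
$\langle p,t\rangle,\langle p,u\rangle\in S_j$.
These sets cover~$C$ because $2^\omega$ is uncountable.
Take a model~$M$ that contains $\langle S_j:j\in\omega\rangle$ and a code
$p\in C$ that is tangled over~$M$.
Fix $j$ and $\sigma$ with $p\in C_{j,\sigma}$ and let $k=|\sigma|$.
The set
\[
\bigcup_{q\in C_{j,\sigma}}\ \prod_{n\le k}b^q_n
\]
belongs to~$M$ and contains $\prod_{n\le k}b^p_n$, so it meets
$\prod_{n\le k}a^p_n$.
This means that $p\to_kq$ for some $q\in C_{j,\sigma}$.
Choose $t\supseteq\sigma^\frown0$ and $u\supseteq\sigma^\frown1$ with
$\langle p,t\rangle,\langle q,u\rangle\in S_j$; these two points are joined.

By $\OGA$ there is an uncountable clique
$\{\langle p_\alpha,t_\alpha\rangle:\alpha\in\omega_1\}$.
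Let $y_\alpha\in A$ be a point for which $p_\alpha$ is a code.
Given an open neighbourhood~$U$ of~$z$ put
\[
I_n=\{\alpha: a^{p_\alpha}_n\subseteq U\text{ and }
             b^{p_\alpha}_n\cap U=\emptyset\}.
\]
If $\alpha,\beta\in I_n$ then $p_\alpha\to_kp_\beta$ fails for all $k\ge n$.
So $\alpha\mapsto t_\alpha\restr n$ is injective on~$I_n$, and $I_n$ is finite.
If $y_\alpha\notin\cl U$ then $\alpha$ belongs to some~$I_n$.
By regularity, then, every neighbourhood of~$z$ contains $y_\alpha$ for all
but countably many~$\alpha$.
As $z\notin A$, no point is repeated uncountably often, and we can pass to an
injective subsequence.
\end{proof}

There are two ways to produce tangled codes, depending on whether every
ultrafilter on~$D$ that converges to~$z$ contains a countable filter base that
does so too.
This division is a pointwise form of the ultra-Fr\'echet property
of~\cite{DH14,DH}.

\begin{lemma}[$\OGA$]\label{lem:ultra}
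Let $\calU$ be an ultrafilter on~$D$ that converges to~$z$, and let
$A\subseteq X\setminus\{z\}$ meet $\bigcap_{F\in\calF}\cl F$ for every
countable filter base $\calF\subseteq\calU$.
Then some $\omega_1$-sequence in~$A$ converges to~$z$.
\end{lemma}

\begin{proof}
Let $M$ be a model with $\calU\in M$ and take $y\in A$ in the closure of every
member of $\calU\cap M$.
Lemma~\ref{lem:net} provides countable $\pi$-nets at~$z$ and at~$y$ that
consist of subsets of~$D$ meeting all members of $\calU\cap M$.
Enumerating their product we obtain a code
$\bigl\langle\langle a_n,b_n\rangle:n\in\omega\bigr\rangle$ for~$y$.
By Lemma~\ref{lem:oga} it suffices to show that it is tangled over~$M$.

Let $R\in M$ satisfy $\prod_{n<k}b_n\subseteq R\subseteq D^k$.
Put $R_k=R$ and, going down, for $i<k$ put
\[
R_i=\bigl\{e\in D^i:\{d\in D:e^\frown d\in R_{i+1}\}\in\calU\bigr\}.
\]
These sets belong to~$M$, because $\calU$ does.
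We have $\prod_{n<i}b_n\subseteq R_i$ by downward induction: if
$e\in\prod_{n<i}b_n$ then $\{d:e^\frown d\in R_{i+1}\}$ belongs to~$M$ and
contains~$b_i$, so its complement is not in~$\calU$.
In particular $\emptyset\in R_0$.

If $i<k$ and $e\in R_i$ then $\{d:e^\frown d\in R_{i+1}\}$ is a member of
$\calU\cap M$, and so it meets~$a_i$.
Starting from~$\emptyset$ we therefore reach, in $k$~steps, a point of
$R\cap\prod_{n<k}a_n$.
\end{proof}

\begin{lemma}[$\OGA$]\label{lem:separable}
If $z$ has uncountable character in $\cl D$ then some $\omega_1$-sequence
converges to~$z$.
\end{lemma}

\begin{proof}
We may assume $X=\cl D$.
By compactness a filter base~$\calF$ converges to~$z$ if and only if
$\bigcap_{F\in\calF}\cl F=\{z\}$.
So Lemma~\ref{lem:ultra}, with $A=X\setminus\{z\}$, lets us assume that every
ultrafilter on~$D$ that converges to~$z$ contains a countable filter base that
converges to~$z$.

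Let $M$ be a model and let $\calO$ be the family of open neighbourhoods of~$z$
that belong to~$M$.
Since $\{z\}$ is not a $G_\delta$-set there is $y\neq z$ in $\bigcap\calO$.
Apply Lemma~\ref{lem:net} to $\{O\cap D:O\in\calO\}$ to find a $\pi$-net
$\{c_l:l\in\omega\}$ at~$y$ of subsets of~$D$ that meet every member
of~$\calO$.

Let $\calR$ consist of the sets $[R]=\{e\in D^\omega:e\restr k\in R\}$, where
$k\ge1$, $R\in M$ and $\prod_{l<k}c_l\subseteq R\subseteq D^k$.
It is a countable filter base on~$D^\omega$.
Each such~$R$ meets $O^k$ for all $O\in\calO$ and hence, by elementarity, for
all neighbourhoods~$O$ of~$z$.
Thus the point $\langle z,z,\ldots\rangle$ of~$X^\omega$ is in the closure of
every member of~$\calR$, and we can extend $\calR$ to an ultrafilter~$\calW$
on~$D^\omega$ that converges to this point.

For each~$l$ the image of~$\calW$ under the $l$th projection contains a
countable filter base~$\calF_l$ that converges to~$z$.
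The members of~$\calR$ together with the sets $\{e:e(l)\in F\}$, for
$l\in\omega$ and $F\in\calF_l$, form a countable subfamily of~$\calW$.
Choose points $e_i\in D^\omega$ such that each set in this subfamily contains
$e_i$ for all but finitely many~$i\in\omega$.
Then $\lim_ie_i(l)=z$ for every~$l$.

Enumerate $\omega^2$ as $\{\langle l_n,j_n\rangle:n\in\omega\}$ and put
\[
a_n=\{e_i(l_n):i\ge j_n\}\qquad\text{and}\qquad b_n=c_{l_n}.
\]
This is a code for~$y$.
To see that it is tangled over~$M$ let $R\in M$ satisfy
$\prod_{n<k}b_n\subseteq R\subseteq D^k$, and take $L$ larger than
$l_0,\dots,l_{k-1}$.
The set
\[
R'=\bigl\{e\in D^L:\langle e(l_n):n<k\rangle\in R\bigr\}
\]
belongs to~$M$ and contains $\prod_{l<L}c_l$, so $[R']\in\calR$.
For large~$i$ we therefore have
$\langle e_i(l_n):n<k\rangle\in R\cap\prod_{n<k}a_n$.
Now apply Lemma~\ref{lem:oga}.
\end{proof}

What remains is the reduction to separable subspaces, which is that
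of~\cite{DH14}, carried out at a given point.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z$ have uncountable character in~$X$.
By Lemma~\ref{lem:separable} we may assume that it has countable character in
every separable closed subspace that contains it.
We can then choose, recursively, a decreasing sequence $\seq{G}$ of closed
$G_\delta$-sets that contain~$z$, and points
$x_\alpha\in G_\alpha\setminus\{z\}$, such that
\[
G_\alpha\cap\cl\{x_\beta:\beta<\alpha\}\subseteq\{z\}.
\]
The $x_\alpha$ are distinct.
If $x\neq z$ is in the closure of the sequence then, by countable tightness,
$x\in\cl\{x_\beta:\beta<\alpha\}$ for some~$\alpha$, and then
$x\notin G_\alpha$.
So every point other than~$z$ has a neighbourhood that contains only countably
many terms.
By compactness $\seq{x}$ converges to~$z$.

The second statement follows because compact $\omega_1$-free spaces have
countable tightness.
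\end{proof}

The top point of the ordinal space $\omega_2+1$ shows that countable tightness
cannot be dropped from the first statement.

\section{Some consequences}\label{sec:consequences}

\subsection*{Hu\v{s}ek's problem}

\begin{corollary}[$\OGA$]\label{cor:diagonal}
Every compact space with a small diagonal is metrizable.
\end{corollary}

\begin{proof}
Such a space~$X$ is $\omega_1$-free, so it has countable tightness.
The same then holds for~$X^2$ and for the quotient of~$X^2$ in which the
diagonal is collapsed to a point.
No $\omega_1$-sequence converges to that point, so by Theorem~\ref{thm:main}
the diagonal is a $G_\delta$-set.
By \v{S}ne\u\i der's theorem $X$ is metrizable.
\end{proof}

On the other hand, we can force over~$L$ with~$\PP$ and then force $\MA$ in
the usual ccc way, with $\cee$ any prescribed regular cardinal
above~$\aleph_1$.
Theorem~\ref{thm:example} applies to the resulting model.
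Recall also that, by a theorem of Jensen, $\square_{\omega_1}$ holds unless
$\omega_2$ is a Mahlo cardinal in~$L$.
This yields the following.

\begin{corollary}
The statement that all compact spaces with a small diagonal are metrizable is
independent of $\ZFC+\MA+{\cee=\aleph_2}$, provided $\ZFC$ is consistent.
If this statement, or the dichotomy, holds together with
$\MA+{\cee>\aleph_2}$ then $\omega_2$ is a Mahlo cardinal in~$L$.\qed
\end{corollary}

\subsection*{Initially $\omega_1$-compact spaces}

A space is initially $\omega_1$-compact if every centred family of at most
$\aleph_1$ many closed sets has non-empty intersection.
Fremlin and Nyikos proved the next result from~$\PFA$, see~\cite{BDFN}.

\begin{corollary}[$\OGA$]
Every initially $\omega_1$-compact Tychonoff space~$Y$ of countable tightness
is compact.
\end{corollary}

\begin{proof}
We first check that $\beta Y$ has countable tightness.
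If not, it has a free sequence $\seq{x}$, and there are continuous functions
$g_\alpha:\beta Y\to[0,1]$ with $g_\alpha(x_\gamma)=0$ for $\gamma<\alpha$ and
$g_\alpha(x_\gamma)=1$ for $\gamma\ge\alpha$.
As $Y$ is dense and initially $\omega_1$-compact there are $y_\gamma\in Y$ with
$g_\alpha(y_\gamma)\le\frac13$ for $\gamma<\alpha$ and
$g_\alpha(y_\gamma)\ge\frac23$ for $\gamma\ge\alpha$.
Some point of~$Y$ is in the closure of every tail of this sequence, and it is
in the closure of no proper initial segment.
This contradicts the countable tightness of~$Y$.

Suppose $z\in\beta Y\setminus Y$.
Take a countable $D\subseteq Y$ and an ultrafilter on~$D$ that converges
to~$z$.
Since $Y$ is countably compact, Lemma~\ref{lem:ultra} applies with $A=Y$.
The closures in~$Y$ of the tails of the resulting sequence have empty
intersection, a contradiction.
\end{proof}

\subsection*{Covering by hyperplanes}

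G{\l}odkowski and Koszmider~\cite{GK} asked whether $\ZFC$ proves that every
non-separable Banach space is a union of $\aleph_1$ many closed hyperplanes.
It does not.

Take a good matrix, with $\FF=\R$, and let $E$ be the closed span
in~$\ell_\infty(\omega_2)$ of its columns $e_\beta=m(\cdot,\beta)$.
By Lemma~\ref{lem:compact} the unit ball of $\ell_1(\omega_2)$ induces a
weak$^*$ compact, absolutely convex and $1$-norming subset of the dual ball
of~$E$, which by the Hahn--Banach theorem is the whole dual ball.
So that ball is homeomorphic to~$K$, and $E$ is not separable.
Given $\aleph_1$ many non-zero functionals, Lemma~\ref{lem:diagonal} provides
a~$\lambda$ such that none of them vanishes on all~$e_{\lambda+n}$.
Each of them then annihilates $\sum_nt^ne_{\lambda+n}$ for only countably many
$t\in(0,1)$, since a non-zero power series has only countably many zeros
there (this step is Klee's argument, see~\cite{GK}).
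By~\cite{JSz} the existence of~$K$ refutes~$\CH$, so some~$t$ gives a vector
outside all the kernels.

\subsection*{What is left open}

We do not know whether $\MA_{\aleph_2}$ refutes the dichotomy without the help
of a $\Delta$-function, nor whether a non-metrizable compact space with a
small diagonal can be first-countable.
Hu\v{s}ek also asked whether every infinite compact space contains a
converging sequence of length $\omega$ or~$\omega_1$.
Theorem~\ref{thm:main} gives a positive answer under~$\OGA$, but our example
has converging $\omega$-sequences and so does not settle that question.

\begin{thebibliography}{99}

\bibitem{BDFN} Z. Balogh, A. Dow, D. H. Fremlin and P. J. Nyikos,
\emph{Countable tightness and proper forcing},
Bull. Amer. Math. Soc. \textbf{19} (1988), 295--298.

\bibitem{BS} J. E. Baumgartner and S. Shelah,
\emph{Remarks on superatomic Boolean algebras},
Ann. Pure Appl. Logic \textbf{33} (1987), 109--129.

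\bibitem{Dow} A. Dow,
\emph{Generalized side-conditions and Moore--Mr\'owka},
Topology Appl. \textbf{197} (2016), 75--101.

\bibitem{DH14} A. Dow and K. P. Hart,
\emph{Reflecting Lindel\"of and converging $\omega_1$-sequences},
Fund. Math. \textbf{224} (2014), 205--218.

\bibitem{DH} A. Dow and K. P. Hart,
\emph{$\PFA$ and $\omega_1$-free compact spaces}, arXiv:2104.13698.

\bibitem{DP} A. Dow and O. Pavlov,
\emph{More about spaces with a small diagonal},
Fund. Math. \textbf{191} (2006), 67--80.

\bibitem{GK} D. G{\l}odkowski and P. Koszmider,
\emph{On coverings of Banach spaces and their subsets by hyperplanes},
arXiv:2103.05097.

\bibitem{Hu} M. Hu\v{s}ek,
\emph{Topological spaces without $\kappa$-accessible diagonal},
Comment. Math. Univ. Carolin. \textbf{18} (1977), 777--788.

\bibitem{Ju} I. Juh\'asz,
\emph{Cardinal functions in topology---ten years later},
Mathematical Centre Tracts 123, Amsterdam, 1980.

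\bibitem{JKS} I. Juh\'asz, P. Koszmider and L. Soukup,
\emph{A first countable, initially $\omega_1$-compact but non-compact space},
Topology Appl. \textbf{156} (2009), 1863--1879.

\bibitem{JS} I. Juh\'asz and L. Soukup,
\emph{How to force a countably tight, initially $\omega_1$-compact and
non-compact space?}, arXiv:math/9505203.

\bibitem{JSz} I. Juh\'asz and Z. Szentmikl\'ossy,
\emph{Convergent free sequences in compact spaces},
Proc. Amer. Math. Soc. \textbf{116} (1992), 1153--1160.

\bibitem{LL} A. J. Lazar and J. Lindenstrauss,
\emph{Banach spaces whose duals are $L_1$ spaces and their representing
matrices}, Acta Math. \textbf{126} (1971), 165--193.

\bibitem{LT} J. L\'opez-Abad and S. Todor\v{c}evi\'c,
\emph{Generic Banach spaces and generic simplexes},
J. Funct. Anal. \textbf{261} (2011), 300--386.

\bibitem{Mo} J. T. Moore,
\emph{Some remarks on the Open Coloring Axiom},
Ann. Pure Appl. Logic \textbf{172} (2021), 102912.

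\bibitem{Ra} M. Rabus,
\emph{An $\omega_2$-minimal Boolean algebra},
Trans. Amer. Math. Soc. \textbf{348} (1996), 3235--3244.

\bibitem{To89} S. Todor\v{c}evi\'c,
\emph{Partition problems in topology},
Contemporary Mathematics 84, Amer. Math. Soc., 1989.

\bibitem{To07} S. Todor\v{c}evi\'c,
\emph{Walks on ordinals and their characteristics},
Progress in Mathematics 263, Birkh\"auser, 2007.

\bibitem{Ve} B. Veli\v{c}kovi\'c,
\emph{Applications of the open coloring axiom},
in: Set theory of the continuum, Springer, 1992, 137--154.

\end{thebibliography}

\end{document}
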